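\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bz}{\mathbf z}
\newcommand{\bU}{\mathbf U}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Localized steady flows in a straight pipe]{Localized steady solutions to the Navier--Stokes equations in a straight pipe}
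\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The stationary Navier--Stokes equations, with no external force and with the no-slip condition, are considered in an infinite straight $3D$ pipe.

The question is whether the Poiseuille flow is the only solution that approaches the Poiseuille flow at both ends. It is the uniqueness part of Leray's problem, and it underlies the reduction of flows in thin junctions to problems on graphs.

We show that the answer is negative. There are smooth simply connected cross-sections that carry a steady flow whose difference from the Poiseuille flow is non-zero and decays exponentially in both directions. Such a cross-section can be obtained from a disk by changing it in an arbitrarily small neighbourhood of one boundary point. In a thin pipe this flow produces a jump of the pressure at a point where there is no node.
\end{abstract}

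\keywords{Poiseuille flow, Leray's problem, Liouville theorem, localized solution, thin junction.
\\
\hspace*{9pt}{\it MSC:} 35Q30, 35B53, 35B25, 35B32, 76D05}

\maketitle
\tableofcontents

\section{Introduction}

A one-dimensional model of a process in a network of thin tubes consists of equations on the edges of a graph and of gluing conditions at its vertices. For a semi-linear parabolic problem in a thin star-shaped junction, Klevtsovskiy and Mel'nyk \cite{KM} derived both by matching a regular ansatz in each tube with an inner ansatz near the node. The first corrector of their approximation jumps at the vertex, and the jumps record the shape of the node. One of the motivations they give is the flow of blood through vessels with local irregularities.

For viscous fluids such an analysis was carried out in \cite{MP,PP}, in regimes where inertia is weak on the scale of the cross-section. The regular ansatz is then the Poiseuille flow. The method presupposes that nothing else can happen inside a straight tube, so that point interactions occur only at nodes. At a finite Reynolds number this leads to a classical question. \emph{Is a steady flow in a straight pipe that tends to the Poiseuille flow at both ends equal to it?}

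This is the uniqueness question in Leray's problem on flows in domains with cylindrical outlets, taken in the simplest such domain (see \cite[Ch.~XIII]{Galdi}). For small flux the answer is positive, by the works of Amick \cite{Amick} and of Ladyzhenskaya and Solonnikov \cite{LS}, even in the class of all bounded solutions.

For large flux the known results also point towards uniqueness. Rabier \cite{Rabier} proved that the linearization at the plane Poiseuille flow is invertible on symmetric fields. Wang and Xie \cite{WX} proved local uniqueness among axisymmetric flows in a circular pipe for every flux, and periodic strips are treated in \cite{SWX1}. Recent contributions are \cite{SWX2}, on the rigidity of the flow in a circular pipe, and \cite{GGKRS}, on plane Couette--Poiseuille flows. The authors of \cite{GGKRS} recall the question whether there are any bounded solutions besides the Poiseuille flow.

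Localized solutions are known for related problems. Pulses of the Ginzburg--Landau equation for the plane Poiseuille flow go back to Hocking and Stewartson \cite{HS}. Afendikov and Mielke \cite{AM} studied pulse solutions of the Navier--Stokes equations between parallel plates by the method of spatial dynamics (see also \cite{IMD}). These pulses are built on travelling waves and are not steady in the frame of the walls.

\subsection{Novelty and method of the study}

We prove (Theorem~\ref{main}) that uniqueness fails: \emph{there are a smooth simply connected cross-section and a steady flow in the corresponding straight pipe that differs from the Poiseuille flow and converges to it exponentially at both ends.} Thus no Liouville theorem for general cross-sections can hold, even for perturbations with a finite Dirichlet integral.

The cross-section is designed so that the linearized problem has stationary waves with a double wave number $k_1$ and a simple wave number $2k_1$, and no others. The construction has three ingredients.

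First, we take a long strip with many asymmetric bumps. In the long-wave limit, the flux of a wave passing sideways through a bump is multiplied by a factor that is not real. The dispersion relation becomes a polynomial in this factor, and its coefficients are the distances between the bumps.

Second, the Reynolds number is large, so there may be further stationary waves that this limit does not see. We prove a short-wave estimate that is uniform in the Reynolds number. With Hartogs' theorem it shows that such waves are isolated, and we then remove them by attaching thin dead-end channels.

Third, the interaction with the wave $2k_1$ gives a cubic amplitude equation whose coefficient can be prescribed. Its solution $\sech$ yields the localized flow.

Several tools are borrowed. The multiplier in Proposition~\ref{short} is the classical one for the Orr--Sommerfeld equation (compare \cite{Rabier,WX}). Section~\ref{thin} uses Reynolds' approximation in thin channels (compare \cite{MP,PP}). The last step is a standard Lyapunov--Schmidt reduction with Fourier cut-offs. The strategy of first designing a degenerate linear problem and then reading off nonlinear solutions is familiar from the work of Pol\'a\v cik \cite{Pol} on parabolic equations.

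\smallskip
Section~\ref{stat} contains the statement of the problem. The linearized problem is studied in Section~\ref{lin}, and the effect of a thin channel on it in Section~\ref{thin}. The cross-section is built in Section~\ref{constr}. The main theorem is stated and proved in Section~\ref{just}, and Section~\ref{comm} discusses its consequences and its limits.

\section{Statement of the problem}\label{stat}

Let $\omega\subset\R^2$ be a bounded domain with $C^\infty$ boundary and $\Omega=\{(x,y):x\in\R,\ y=(y_1,y_2)\in\omega\}$. We consider the problem
\begin{equation}\label{NS}
-\Delta\bu+\bu\cdot\nabla\bu+\nabla\mathsf p=0,\quad \dv\bu=0\ \ \text{in }\Omega,\qquad
\bu=0\ \ \text{on }\partial\Omega,\qquad \int_\omega u_x\,dy=F .
\end{equation}
Let $-\Delta W=1$ in $\omega$ and $W=0$ on $\partial\omega$. The Poiseuille flow is
$$
\bU=GW(y)\,\mathbf e_x,\qquad \mathsf p=-Gx,\qquad\text{where}\quad F=G\int_\omega W\,dy .
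$$

\begin{definition}
A smooth solution $\bu\ne\bU$ of \eqref{NS} is called \emph{localized} if $\bu-\bU$ and all its derivatives are $\mathcal O(e^{-c|x|})$ for some $c>0$.
\end{definition}

Our goals are to
\begin{itemize}
\item find a cross-section for which the linearized problem has a prescribed resonance and no other stationary waves;
\item derive and justify the amplitude equation at this resonance;
\item obtain a localized solution from it.
\end{itemize}

\subsection{Comments to the statement}

We call $\omega$ \emph{admissible} if it is also simply connected and symmetric under $y_2\mapsto-y_2$. Its closure then meets the $y_1$-axis in a segment, whose left and right ends $\mathsf a,\mathsf b$ we call the \emph{tips}. \emph{All functions below are even}: scalars and the $x$- and $y_1$-components of vectors are even in $y_2$, and the $y_2$-components are odd.

A \emph{deformation} is a family $\omega_t=(\mathrm{id}+\sum t_i\Theta_i)\omega_0$, where $t$ is small and the $\Theta_i$ are smooth even vector fields that are constant near the tips. We pull all problems back to $\omega_0$, using the Piola transform for vector fields. Their coefficients, including $W$, are then holomorphic in $t$, and the form of the equations near the tips is unchanged.

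The dilation $\omega\mapsto\varsigma\omega$ takes solutions to solutions, with $F\mapsto\varsigma F$ and $G\mapsto\varsigma^{-3}G$. We write $\|\cdot\|$ for the $L^2$-norm and $(\cdot,\cdot)$ for the bilinear $L^2$-pairing.

\section{The linearized problem}\label{lin}

Put $\lambda=ikG$, $\tau=k^2$ and $L=\tau-\Delta+\lambda W$. A perturbation $e^{ikx}(u,ikv)$ of the velocity, with the pressure $ikp\,e^{ikx}$, solves the linearized problem if
\begin{equation}\label{dir}
Lu+\lambda v\cdot\nabla W=\tau p,\qquad Lv+\nabla p=0,\qquad \dv v=-u\quad\text{in }\omega,
\end{equation}
and $u=0$, $v=0$ on $\partial\omega$. The transposed problem, also with zero boundary values of $\varphi$ and $w$, is
\begin{equation}\label{adj}
L\varphi=\pi,\qquad Lw+\nabla\pi+\lambda\varphi\nabla W=0,\qquad \dv w=-\tau\varphi .
\end{equation}
Both correspond to the form
$$
\mathfrak a(v,w)=\int_\omega\big[\nabla u\cdot\nabla\varphi+\nabla v:\nabla w+(\tau+\lambda W)(u\varphi+v\cdot w)+\lambda(v\cdot\nabla W)\varphi\big]dy
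$$
on $V=\{v\in H^1_0(\omega)^2:\dv v\in H^1_0(\omega)\}$, where $u=-\dv v$ and $\varphi=-\tau^{-1}\dv w$. For $\re\tau>0$ the form is coercive at $\lambda=0$, and the terms with $\lambda$ are compact. So it is a holomorphic Fredholm family of index zero. It fails to be invertible on an analytic hypersurface $\mathcal Z\subset\C\times\{\re\tau>0\}$ (possibly empty) that does not meet $\{\lambda=0\}$. A real pair $(k,G)$ with $k>0$ is called \emph{critical} if $(ikG,k^2)\in\mathcal Z$.

Near a point where the kernel has dimension $n$, choose $e_i,e_i^*\in C_0^\infty(\omega)^2$ so that
$$
\tilde{\mathfrak a}(v,w)=\mathfrak a(v,w)+\sum_{i=1}^n(v,e_i)(e_i^*,w)
$$
is invertible. Define $v_i,w_j$ by $\tilde{\mathfrak a}(v_i,\cdot)=(e_i^*,\cdot)$ and $\tilde{\mathfrak a}(\cdot,w_j)=(\cdot,e_j)$, with pressures $p_i,\pi_j$. Put
$$
\mathcal G_{ji}=(v_i,e_j)=(e_i^*,w_j),\qquad \cD=\det(I-\mathcal G).
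$$
The zero set of this \emph{local determinant} is $\mathcal Z$. Any other finite-dimensional Schur reduction changes $\cD$ by a non-vanishing holomorphic factor. If $n=1$, then
\begin{equation}\label{pole}
\mathfrak a^{-1}=\tilde{\mathfrak a}^{-1}+\cD^{-1}\,v_1\otimes w_1 .
\end{equation}

\subsection{A priori estimates}

\begin{proposition}\label{short}
There is $\tau_0=\tau_0(\omega)$ such that \eqref{dir} has only the zero solution if $\tau\ge\tau_0$ and $\re\lambda\ge0$.
\end{proposition}

\begin{proof}
Suppose there is a non-zero solution. The real part of $\mathfrak a(v,\bar v)=0$ gives
$\tau\|u\|^2+\tau^2\|v\|^2\le C|\lambda|\|u\|\|v\|$. Hence $\epsilon:=|\lambda|^{-1/3}\le C\tau^{-1/2}$. Put
$$
M=\tau-\Delta,\qquad X=\nabla W\cdot\nabla,\qquad H=\nabla^2W,\qquad \|f\|_j^2=\sum_{i\le j}\tau^{j-i}\|\nabla^if\|^2 .
$$
Let $\chi$ be a smooth function of $W/\epsilon$ equal to $1$ for $W<\epsilon$ and to $0$ for $W>2\epsilon$. Recall that $W$ is comparable to the distance to $\partial\omega$ and that $|\nabla W|^2+W^2\ge c$. Integrating $\dv(W\nabla W|f|^2)$ we get
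\begin{equation}\label{hardy}
\|f\|^2\le C\|W^{1/2}f\|\big(\|W^{1/2}\nabla f\|+\|W^{1/2}f\|\big).
\end{equation}

\emph{Step 1.} If $Lf=g$ and $f|_{\partial\omega}=0$, then
\begin{equation}\label{sc}
\|f\|_2\le C\|g\|,\qquad \|f\|_2+\epsilon^{-1}\|\nabla f\|\le C\Gamma,\qquad\text{where }\ \Gamma=\epsilon^{1/2}\tau^{-1/4}\|g\|_1 .
\end{equation}
Testing with $\bar f$ and using Poincar\'e's inequality in $\{W<\epsilon\}$ gives $\epsilon^{-2}\|f\|+\epsilon^{-1}\|\nabla f\|\le C\|g\|$. Testing with $W\bar f$ then gives $\|\lambda(W+\epsilon)f\|\le C\|g\|$. So $\|Mf\|\le C\|g\|$, which is the first bound.

By duality, $\|f\|\le C\epsilon^3\|g/(W+\epsilon)\|$. The trace inequality on the level curves of $W$ now yields $\|f\|\le C\epsilon^2\Gamma$ and $\|\chi g\|+\epsilon\|\nabla((1-\chi)g)\|\le C\Gamma$. Test with $-\Delta\bar f$ and integrate by parts in the term with $(1-\chi)g$:
$$
\|\Delta f\|^2\le C\epsilon^{-1}\Gamma\|\nabla f\|+C\Gamma\|\Delta f\| .
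$$
Since $\|\nabla f\|^2\le\|f\|\|\Delta f\|$, the second bound follows.

\emph{Step 2.} Every smooth $f$, with no boundary condition, satisfies
\begin{equation}\label{rel}
\|f\|_1\le C\big(\|Xf\|+\|WMf\|\big).
\end{equation}
Indeed, with $\mathsf e=|\nabla f|^2+\tau|f|^2$ we have
\begin{gather*}
\re\int Mf\,WX\bar f=\|Xf\|^2+\int WH\nabla f\cdot\nabla\bar f-\tfrac12\int(|\nabla W|^2-W)\,\mathsf e,\\
\int W^2\mathsf e=\re\int W\bar f\,(WMf-2Xf).
\end{gather*}
The second identity bounds $\int W^2\mathsf e$ by the square of the right-hand side of \eqref{rel}. The first then bounds $\int|\nabla W|^2\mathsf e$, because $CW\le\frac14|\nabla W|^2+C'W^2$.

\emph{Step 3.} Put $\zeta=v\cdot\nabla W$ and $h=H:\nabla v$. As $v$ and $\dv v$ vanish on $\partial\omega$, we have $\zeta\in H^2_0$. From \eqref{dir} and $\Delta W=-1$,
\begin{gather}
Mp=2\lambda\zeta,\qquad L\zeta=-Xp-2h,\label{pz}\\
M^2\zeta+\lambda(WM\zeta+\zeta)=2H:\nabla^2p-2Mh .\label{OS}
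\end{gather}
Let $E^2=\int W(|\nabla\zeta|^2+\tau|\zeta|^2)$. By \eqref{hardy}, $\|\zeta\|\le C\tau^{-1/4}E$. Also $\|h\|_1\le C\|\nabla p\|$ by \eqref{sc}.

We apply to \eqref{OS} the parameter-elliptic estimate $\|\zeta\|_3\le C\|M^2\zeta\|_{-1}$, where $\|\cdot\|_{-1}$ is dual to $\|\cdot\|_1$ on $H^1_0$ (see \cite{AV}). Since $WM\zeta+\zeta=M(W\zeta)+2X\zeta$, we obtain $\|\zeta\|_3\le C(|\lambda|E+\|\nabla p\|)$. By \eqref{pz}, $\|Xp\|_1$ has the same bound. Now \eqref{rel} for $f=\partial_ip$ gives $\|\nabla p\|_1\le C(|\lambda|E+\|\nabla p\|)$. For large $\tau$ the last term is absorbed. Using \eqref{sc} again, we get
\begin{equation}\label{pb}
\|\nabla p\|_1\le C|\lambda|E,\qquad \|h\|_1+\epsilon^{-1}\|h\|\le C\epsilon^{1/2}\tau^{-1/4}|\lambda|E .
\end{equation}

\emph{Step 4.} On the scale $\epsilon$, equation \eqref{OS} has bounded coefficients in $\{W<3\epsilon\}$. Caccioppoli's inequality, Poincar\'e's inequality and \eqref{pb} give
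$$
\|\nabla^2\zeta\|_{L^2(W<2\epsilon)}\le C\big(\epsilon^{-2}\|\zeta\|_{L^2(W<3\epsilon)}+\epsilon^2\|\nabla^2p\|+\|h\|\big)\le C\big(\epsilon^{-1}\|\nabla\zeta\|+\epsilon^{-3/2}E\big).
$$
Hence \eqref{hardy} for $f=\chi\nabla\zeta$ gives $\|\nabla\zeta\|^2\le C\epsilon^{-1}E^2+C\epsilon^{-1/2}E\|\nabla\zeta\|$. Therefore $\|\zeta\|_1\le C\epsilon^{-1/2}E$.

Finally, multiply \eqref{OS} by $\bar\zeta/\lambda$, integrate and take the real part:
$$
\re(\lambda^{-1})\|M\zeta\|^2+E^2+\tfrac32\|\zeta\|^2\le C|\lambda|^{-1}\big(\|\nabla^2p\|\|\zeta\|+\|h\|_1\|\zeta\|_1\big)\le C\tau^{-1/4}E^2 .
$$
For large $\tau$ we get $E=0$. Then $\nabla p=0$ by \eqref{pb}, so $v=0$ and $u=0$.
\end{proof}

We regard $\cD$ as a function of $(k,G)$ and put $\cD^\#(k,G)=\overline{\cD(\bar k,\bar G)}$.

\begin{proposition}\label{isol}
Every critical pair is an isolated common zero of $\cD$ and $\cD^\#$ in $\C^2$.
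\end{proposition}

\begin{proof}
The set $\mathcal Z$ is invariant under complex conjugation. So the common zeros correspond to points of
$\mathcal Z'=\{(\lambda,\tau):(\pm\lambda,\tau)\in\mathcal Z\}$. Let $\mathcal X$ be the union of the one-dimensional components of $\mathcal Z'$. It is a closed hypersurface, so its complement in $\C\times\{\re\tau>0\}$ is pseudoconvex. By Hartogs' theorem \cite[\S2.6]{Hor}, the function
$$
\tau\mapsto-\log\inf\{|\lambda|:(\lambda,\tau)\in\mathcal X\}
$$
is subharmonic or identically $-\infty$. By Proposition~\ref{short} it equals $-\infty$ on the ray $\tau\ge\tau_0$, which is not polar. Hence $\mathcal X$ is empty.
\end{proof}

The \emph{multiplicity} of a critical pair is its multiplicity as a zero of the map $(\cD,\cD^\#)$.

\subsection{The resolvent}\label{res}

Fix a real $G$. Let $\cR(k):L^2(\omega)^3\to H^2(\omega)^3$ send the amplitude of a force $e^{ikx}\mathbf f(y)$ to the amplitude of the velocity in the linearized problem. It is meromorphic near the real axis. For large $|k|$ the Oseen terms are a small perturbation of the Stokes operator, so
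$\|\cR(k)\mathbf f\|_{H^2}+|k|^2\|\cR(k)\mathbf f\|\le C\|\mathbf f\|$.

It is also holomorphic at $k=0$. To see this, take as unknowns the velocity, the mean-free part of the pressure, and $ik$ times the mean pressure. Split the continuity equation into its mean-free part and the condition $\int u=0$. At $k=0$ we obtain a plane Stokes problem followed by a Dirichlet problem, and this system is uniquely solvable because $\int W>0$.

Thus, for bounded $G$, the critical values of $k$ lie in a compact subset of $(0,\infty)$. By Proposition~\ref{isol} there are only finitely many critical pairs with $G$ in a bounded interval.

\section{Cross-sections with a thin channel}\label{thin}

Let $K$ be admissible, with the origin at its right tip $\mathsf b$. We attach to it the channel $\{|y_2|<d,\ y_1<\ell\}$. The two corners are rounded within distance $2d$ of $\mathsf b$, and the end $\ell-d<y_1<\ell$ is closed by a cap. We do this so that the new domain $K_d\supset K$ is admissible and its boundary is uniformly smooth on the scale $d$. A second channel may be attached at $\mathsf a$. Let $N=K_d\setminus K$. The arc $\partial K\cap K_d$ is called the \emph{mouth}. Velocities on $K$ are extended by zero.

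For $\psi\in H_0^1(K_d)$ we have $\|\psi\|_{L^2(N)}\le Cd\|\nabla\psi\|$ and $\|\psi\|_{L^2(\rm mouth)}\le Cd^{1/2}\|\nabla\psi\|$. Let $\phi$ and $\phi^0$ solve the Dirichlet problem for $-\Delta\phi=f$ in $K_d$ and in $K$. Then
\begin{equation}\label{scal}
\|\nabla(\phi-\phi^0)\|\le Cd^{1/2}\|f\|,\qquad \|\nabla\phi\|_{L^4}\le C\|f\| .
\end{equation}
The first bound is the energy estimate. The second follows from it by summing the local elliptic estimates over disks of radius $d$. In the same way, the function $W_d$ of $K_d$ satisfies $\|\nabla(W_d-W)\|\le Cd$ and $|\nabla W_d|\le C$.

Put $\vartheta(y_2)=3(d^2-y_2^2)/(4d^3)$. For a velocity $w$ and a pressure $\pi$ in the channel define
$$
q(s)=\int w_1(s,y_2)\,dy_2,\qquad Q=\frac{3q}{2d^3},\qquad [\pi](s)=\frac1d\int_{s<y_1<s+d}\pi\vartheta\,dy .
$$

\begin{proposition}\label{mouth}
Let $-\Delta w+\nabla\pi=f$ and $\dv w=g$ in $K_d$, with $w=0$ and $g=0$ on $\partial K_d$. Assume that $\|f\|_{L^4}+\|g\|_{W^{1,4}}+|\int_K\pi|\le C$. Let $(w^0,\pi^0)$ solve the same problem in $K$, with $g$ replaced by $g$ minus its mean over $K$ and with $\int_K\pi^0=\int_K\pi$. Put
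$$
\mathcal E=d^{1/4}+d^{-1}\|f\|_{L^1(N)}+d^{-1}\|g\|_{L^2(N)}+d^{-5/2}\sup|q| .
$$
Then $\pi^0$ is bounded in $W^{1,4}(K)$, and for $2d\le s\le\ell-2d$
\begin{equation}\label{m1}
\|\nabla(w-w^0)\|+\|\pi-\pi^0\|_{L^2(K)}\le Cd\,\mathcal E,\qquad
\Big|[\pi](s)-\pi^0(\mathsf b)+\int_{2d}^sQ\Big|\le C\mathcal E .
\end{equation}
\end{proposition}

\begin{proof}
By the $L^4$-theory of the Stokes problem \cite[Ch.~IV]{Galdi}, $\nabla w^0$ and $\pi^0$ are bounded in $W^{1,4}\subset C^{1/2}$. At $\mathsf b$ the tangential derivative of $w^0$ vanishes, and $\partial_1w^0_2=0$ by symmetry. The remaining entry is $\partial_1w_1^0=\dv w^0$. It is $\mathcal O(d^{1/2}+d^2\mathcal E)$, because $g$ vanishes within distance $Cd$ of $\mathsf b$ and $|\int_Kg|=|\int_Ng|\le Cd^2\mathcal E$.

Extend $\pi^0$ into each channel by its value at the tip. Then $(w^0,\pi^0)$ leaves in the momentum equation the residual $f|_N$ and a stress of size $\mathcal O(d^{1/2}+d^2\mathcal E)$ on the mouth. The $H^{-1}$-norm of these is at most $Cd\,\mathcal E$.

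Next we solve the divergence equation in $K$ and in overlapping cells of diameter about $d$ that cover $N$, passing the flux from cell to cell. This gives a field in $H^1_0(K_d)$ with the same divergence as $w-w^0$ and with norm at most $C(\|g\|_{L^2(N)}+d^{-3/2}\sup|q|)$. The energy estimate now bounds $\nabla(w-w^0)$.

Ne\v cas' inequality, applied in $K$ and then in $K_d\cap\{|y|<4d\}$, gives the bound for $\pi-\pi^0$ and shows that $|[\pi](2d)-\pi^0(\mathsf b)|\le C\mathcal E$.

Finally, test the equation with $(\chi(y_1)\vartheta(y_2),0)$, where $\chi$ is the trapezoid of height one that rises on $(2d,3d)$ and falls on $(s,s+d)$. Since $-\vartheta''=3/(2d^3)$, we get
$$
[\pi](s)-[\pi](2d)+\int\chi Q=\mathcal O\big(d^{-1}\|\nabla w\|_{L^2(N)}+d^{-1}\|f\|_{L^1(N)}\big),
$$
and \eqref{m1} follows.
\end{proof}

Now let $\omega_t$ be a deformation, and let $\omega_t^{d,\ell}$ be $\omega_t$ with one channel at $\mathsf b$. Fix a real pair $(k_*,G_*)$ with $k_*>0$, and fix $e_i,e_i^*$ for $\omega_0$ at this pair. We use the same $e_i,e^*_i$ for the new domains. Put $Y_\ell(k)=k\tanh k\ell$.

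\begin{proposition}\label{arm}
The following holds as $d\to0$, uniformly for $(k,G,t)$ in a complex neighbourhood of $(k_*,G_*,0)$. In {\rm(ii)} and {\rm(iii)}, $t$ is real.
\begin{enumerate}
\item[(i)] The form $\tilde{\mathfrak a}$ on $\omega_t^{d,\ell}$ is invertible. The solutions $v_i,w_j$ and the determinant $\cD^{d,\ell}$ converge to those of $\omega_t$, the solutions in the norm of $V$.
\item[(ii)] The pressures at the new right tip tend to $p_i(\mathsf b)/\cosh k\ell$ and $\pi_j(\mathsf b)/\cosh k\ell$.
\item[(iii)] $\cD^{d,\ell}-\cD^{d,\ell'}=d^3(Y_\ell-Y_{\ell'})E+o(d^3)$, where $E$ is holomorphic and independent of $\ell,\ell'$. If $n=1$, then $E=-\frac23p_1(\mathsf b)\pi_1(\mathsf b)$.
\end{enumerate}
Moreover, for bounded real $G$ and small real $t$, the critical values of $k$ stay in a compact subset of $(0,\infty)$ that is independent of $d$.
\end{proposition}

\begin{proof}
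Suppose that the inverses of $\tilde{\mathfrak a}$ are unbounded. A normalized sequence of approximate null vectors has a weak limit in $V(\omega_t)$, and this limit is zero by the invertibility on $\omega_t$. The convergence is strong in $L^2$, so the coercivity of the principal part gives a contradiction.

The solutions for $\omega_t$ are smooth. In $\omega_t^{d,\ell}$ they leave bounded residuals on the mouth and terms with $W_d-W$. So the errors in $V$ are $\mathcal O(d)$. This proves (i) and shows that
\begin{equation}\label{en}
\|\nabla u\|_{L^2(N)}+\|\nabla v\|_{L^2(N)}\le Cd
\end{equation}
for $v=v_i$. We treat $v_i$; the argument for $w_j$ is the same.

On a cell of $N$, the first equation in \eqref{dir} controls the mean of $p$ and the second controls its oscillation. This gives $\|p\|_{L^2(N)}\le C$ and $\|p-[p]\|\le Cd$ in the straight part. In $\omega_t$ the pressures converge in $L^2$. By \eqref{scal}, Proposition~\ref{mouth} applies, and $\mathcal E=\mathcal O(1)$ by \eqref{en}. Test the first equation in \eqref{dir} with $\chi\vartheta$, where $\chi$ is a trapezoid from $s$ to $\ell-d$. Since $q'=-\int u\,dy_2$, we get
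\begin{equation}\label{m2}
\Big|Q(s)-\tau\int_s^{\ell-2d}[p]\Big|\le Cd^{-1}\|\nabla u\|_{L^2(y_1>s)}+Cd .
\end{equation}
The problem $f''=k^2f$, $f(0)=f'(\ell)=0$ has only the zero solution for $\re k>0$. Hence \eqref{m1} and \eqref{m2} show that $[p]$ and $Q$ are bounded. In particular, $\mathcal E\to0$.

Let $\theta(y_1)$ be a cut-off that vanishes near the mouth and equals one for $y_1>s$. Test the first two equations in \eqref{dir} with $\theta^2\bar u/\tau$ and $\theta^2\bar v$. The pressure contributes $\int(\theta^2)'p\bar v_1=\mathcal O(d^3)$, and the other error terms are $\mathcal O(d^3)$ by \eqref{en}. Thus
\begin{equation}\label{loc}
\|\nabla u\|_{L^2(y_1>s)}+\|\nabla v\|_{L^2(y_1>s)}\le C_sd^{3/2}\qquad(s>0).
\end{equation}
Now the errors in \eqref{m1} and \eqref{m2} tend to zero, so
$$
[p](s)\to p_i(\mathsf b)\frac{\cosh k(\ell-s)}{\cosh k\ell},\qquad Q(s)\to p_i(\mathsf b)\frac{k\sinh k(\ell-s)}{\cosh k\ell}.
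$$
The first limit is uniform. By \eqref{loc} and the local estimates on the scale $d$, the oscillation of $p$ in the cap tends to zero. This proves (ii).

For (iii), apply Green's formula to $v=v_i$ for the length $\ell$ and $w=w_j$ for the length $\ell'$. Use a cut-off $\theta(y_1)$ that equals one on $\omega_t$ and falls to zero in the common part of the channels. On its support the two functions $W_d$ differ by $\mathcal O(e^{-c/d})$. By \eqref{loc} the viscous commutators are $\mathcal O(d^4)$. Therefore
$$
\mathcal G^{d,\ell}_{ji}-\mathcal G^{d,\ell'}_{ji}=\int\theta'(pw_1-\pi v_1)\,dy+\mathcal O(d^4)=\tfrac23d^3p_i(\mathsf b)\pi_j(\mathsf b)(Y_\ell-Y_{\ell'})+o(d^3),
$$
and (iii) follows.

At a critical pair the energy identity gives
$$
\|\nabla u\|^2+k^2\|u\|^2+k^2\|\nabla v\|^2+k^4\|v\|^2\le|G|\,\Big|\int(kv\cdot\nabla W_d)\bar u\Big| .
$$
This excludes large $k$. Suppose that $k\to0$ and $d\to0$, and normalize the left-hand side to one. A weak limit of $kv$ is a solution of the homogeneous Stokes problem in the limit domain, so it is zero. Then the right-hand side tends to zero, which is a contradiction.
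\end{proof}

\begin{remark}\label{join}
Part {\rm(i)} and the last assertion hold, with the same proofs, when the channel joins the tips of two disjoint admissible domains. The limit problem is then posed on their union.
\end{remark}

\section{Construction of a resonant cross-section}\label{constr}

Put $\mathcal B(\bv,\bv')=\bv\cdot\nabla\bv'+\bv'\cdot\nabla\bv$. Let $e^{ik_jx}(u^{(j)},ik_jv^{(j)})$, $j=1,2$, be two waves, and let $(\varphi,w)$ solve \eqref{adj} at $k_3=k_1+k_2$. The obstruction to solving the linear problem with the force $\mathcal B$ is the pairing of this force with $(\varphi,w/ik_3)$. With $\lambda_j=ik_jG$, this pairing equals $\mathcal T/G$, where
\begin{multline}\label{T}
\mathcal T=\int\big[\lambda_3u^{(1)}u^{(2)}+\lambda_1v^{(1)}\!\cdot\nabla u^{(2)}+\lambda_2v^{(2)}\!\cdot\nabla u^{(1)}\big]\varphi\\
+\lambda_3^{-1}\int\big[\lambda_2^2u^{(1)}v^{(2)}+\lambda_1^2u^{(2)}v^{(1)}+\lambda_1\lambda_2\big(v^{(1)}\!\cdot\nabla v^{(2)}+v^{(2)}\!\cdot\nabla v^{(1)}\big)\big]\cdot w .
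\end{multline}

\begin{definition}\label{reson}
A deformation $\omega_t$, $t\in\R^6$, of an admissible domain is called \emph{resonant} at $(k_1,G)$ if the following holds at $t=0$.
\begin{enumerate}
\item[\bf R1.] The kernels at $k_1$ and $2k_1$ are one-dimensional, and the local determinants have zeros in $k$ of orders exactly $2$ and $1$ there. The map
$J=\big(\cD(k_1),\partial_k\cD(k_1),\cD(2k_1)\big)\in\C^3$ has an invertible derivative in $t$.
\item[\bf R2.] $\mathcal T\ne0$ for the pairs of wave numbers $(k_1,k_1)$ and $(2k_1,-k_1)$.
\item[\bf R3.] Both at $k_1$ and at $2k_1$, the values of the product $p\pi$ of the eigenpressures at the two tips are linearly independent over $\R$.
\end{enumerate}
\end{definition}

\subsection{Regular parts}\label{regular}

We let $G\to\infty$ with $\lambda$ fixed. Then $\tau\to0$, and $\tau p$ becomes a constant $P$. The limit problems are
\begin{gather}
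Lu+\lambda v\cdot\nabla W=P,\qquad Lv+\nabla p=0,\qquad \dv v=-u,\label{d0}\\
L\varphi=\pi,\qquad Lw+\nabla\pi+\lambda\varphi\nabla W=0,\qquad \dv w=0,\label{a0}
\end{gather}
with $L=-\Delta+\lambda W$. Below, $|\lambda|$ is small.

In the strip $S=\{|y_2|<1\}$ we have $W=W_S=(1-y_2^2)/2$, and there are the solutions
\begin{equation}\label{expl}
(u,v)=\big(Pu_S,\ g(y_1)u_S\,\mathbf e_1\big)\quad\text{with }g'=-P,\qquad (\varphi,w,\pi)=c\,(\varphi_S,0,\pi_S).
\end{equation}
Here $u_S,\varphi_S,\pi_S$ depend only on $y_2$, and
$$
Lu_S=1,\quad L\varphi_S=\pi_S,\quad \pi_S'=-\lambda\varphi_SW_S',\quad u_S(\pm1)=\varphi_S(\pm1)=0,\quad \pi_S(\pm1)=1 .
$$
Put $m(\lambda)=\int\varphi_S=\int u_S\pi_S\ne0$.

We consider simply connected symmetric domains made of segments of $S$, finite or semi-infinite, and of copies of two fixed \emph{pieces}, a bump and a cap. Let $r$ be the distance to the nearest piece. The midpoint of a semi-infinite segment is understood to be at infinity. For a small fixed $\beta>0$, the following facts hold in norms with the weight $e^{\beta r}$. The constants do not depend on the number or the lengths of the segments.
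\begin{enumerate}
\item[(a)] $L:H^1_0\to H^{-1}$ is invertible. On the segments, $W-W_S$ and its gradient are $\mathcal O(e^{-2\beta r})$.
\item[(b)] The Stokes problem for $L$ is uniquely solvable in the class $w=\curl\psi$, $\psi\in H^2_0$.
\item[(c)] A function with zero mean on a unit cell at each midpoint is bounded in $L^2$ by the $H^{-1}$-norm of its gradient. A function with zero integral between consecutive midpoints is the divergence of a field whose $H^1_0$-norm is bounded by its $L^2$-norm.
\end{enumerate}
Facts (a) and (b) follow by conjugating coercive forms with the weight. Fact (c) follows from the corresponding estimates on unit cells and Hardy's inequality, summing from the midpoints.

Given a solution of \eqref{d0} or \eqref{a0}, we subtract on the $j$th segment a solution \eqref{expl}, cut off near the pieces. We choose $g_j$ so that the remainder $(u',v')$ has zero flux at the midpoint. We choose $c_j$ so that the remainder $(\varphi',w,\pi')$ has zero mean pressure there. The remainders satisfy the same equations, with right-hand sides that decay like $e^{-2\beta r}$.

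Up to these right-hand sides, (a)--(c) give $\|u'\|\le C|\lambda|\|v'\|$ and $\|v'\|\le C\|u'\|$. Likewise $\|w\|+\|\pi'\|\le C|\lambda|\|\varphi'\|$ and $\|\varphi'\|\le C\|\pi'\|$. Here the norms are weighted, in $H^1$ for velocities and in $L^2$ for the pressure. Hence, for $|\lambda|<\lambda_0$, with $\lambda_0$ independent of the number of pieces,
\begin{equation}\label{rem}
\|(u',v')\|\le C\Big(|P|+\max_j\sup|g_j|\Big),\qquad \|(\varphi',w,\pi')\|\le C\max_j|c_j| .
\end{equation}
The constant $C$ in \eqref{rem} may depend on the number of pieces.

\subsection{Inner part}

The \emph{cell} is the infinite strip with one bump. We look for solutions of \eqref{a0}, and of \eqref{d0} with $P=0$, whose remainders have finite weighted norms. We prescribe $c$, respectively $g$, on the left segment and treat the value on the right segment as an unknown.

At $\lambda=0$ the systems are triangular, and by (a)--(c) the corresponding operators are isomorphisms. So they are isomorphisms for small $\lambda$, and the solutions are holomorphic in $\lambda$. Let $c=1$ on the left give $c=\rho(\lambda)$ on the right. By Green's formula, $g=1$ on the left gives $g=1/\rho(\lambda)$ on the right. In the same way, in a capped half-strip the solution of \eqref{a0} is determined by $c$, and its pressure at the tip is $c(1+\mathcal O(\lambda))$.

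\begin{proposition}\label{cell}
The bump can be chosen so that
$$
\rho(\lambda)=1+\rho_2\lambda^2+\rho_3\lambda^3+\dots\quad\text{with real coefficients and }\rho_3\ne0 .
$$
Moreover, let $\mathcal T_{\rm cell}$ be \eqref{T} evaluated on the cell solutions with $g=1$ and $c=1$ on the left. Then $\mathcal T_{\rm cell}\ne0$ for $(\lambda_1,\lambda_2)=(is,is)$ and $(2is,-is)$, if $s>0$ is small.
\end{proposition}

\begin{proof}
\emph{Step 1.} In Steps 1 and 2 we normalize $-\Delta W=4$, which only rescales $\lambda$. In any domain the expansion of a solution of \eqref{a0} in powers of $\lambda$ can be started with $\pi_0=4$, $\varphi_0=W$, $\pi_1=-W^2/2$, $w_0=w_1=0$. It continues with
\begin{equation}\label{rec}
\begin{aligned}
-\Delta\varphi_1&=-\tfrac32W^2,& -\Delta w_2+\nabla\pi_2&=-\varphi_1\nabla W,\\
-\Delta\varphi_2&=\pi_2-W\varphi_1,& -\Delta w_3+\nabla\pi_3&=-\varphi_2\nabla W-Ww_2 .
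\end{aligned}
\end{equation}
So $\rho$ has no linear term, and $4\rho_3$ is the difference of the wall values of $\pi_3$ at $y_1=\pm\infty$.

We first solve \eqref{rec} in the perturbed disk $K$ bounded by the zero curve of
$$
W=1-r^2+\eta r^3\cos3\theta ,
$$
where $(r,\theta)$ are polar coordinates and $\eta$ is small. Define polynomials vanishing at zero by
$$
\Phi_1'=-\tfrac18(1+W+W^2),\qquad \Phi_2'=\tfrac1{384}(9+9W+9W^2+3W^3+W^4),\qquad \Pi_{j+1}'=-\Phi_j .
$$
Since $-\Delta\Phi(W)=-4((1-W)\Phi')'+8\eta\,\Phi''r^3\cos3\theta+\mathcal O(\eta^2)$, they solve \eqref{rec} for $\eta=0$. Up to $\mathcal O(\eta^2)$ we have, with $z=1-r^2$,
$$
\varphi_j=\Phi_j(W)+\eta f_j(z)r^3\cos3\theta,\quad \pi_j=\Pi_j(W)+\eta\varpi_j(z)r^3\cos3\theta,\quad w_j=\eta\curl\big(h_j(z)r^3\sin3\theta\big).
$$
Here $\curl\psi$ has the polar components $(r^{-1}\partial_\theta\psi,-\partial_r\psi)$, and $f_j(0)=h_j(0)=h_j'(0)=0$. On these coefficients $-\Delta$ acts as
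$$
\cN f=16f'-4(1-z)f''=-4(1-z)^{-3}\big((1-z)^4f'\big)' .
$$
Taking the curl and the angular component of the Stokes equations, we obtain
\begin{gather*}
\cN f_1=1+2z,\qquad \cN^2h_2=6f_1,\qquad \varpi_2=-\cN h_2+\tfrac23(1-z)(\cN h_2)',\\
\cN f_2=\varpi_2-zf_1-8\Phi_2''(z),\qquad \cN^2h_3=6f_2-z\,\cN h_2-6h_2+4(1-z)h_2' .
\end{gather*}
At $z=0$ the formula for $\varpi_2$ holds also for $\varpi_3$, with $h_3$ in place of $h_2$. Integration by parts turns it into
\begin{equation}\label{v3}
\varpi_3(0)=\int_0^1(1-z)^3\Big(\frac z4+\frac16\Big)\cN^2h_3\,dz .
\end{equation}
The first equations give
\begin{gather*}
f_1=\frac{7z+4z^2}{80},\qquad h_2=\frac{183z^2+130z^3+20z^4}{537600},\\
\cN h_2=-\frac{61}{22400}+\frac z{128}+\frac{z^2}{64}+\frac{z^3}{240},\qquad
\varpi_2=\frac{533}{67200}+\frac z{128}-\frac{9z^2}{320}-\frac{z^3}{80}.
\end{gather*}
On $[0,1]$ we have $\varpi_2\le\frac1{60}$ and $8\Phi_2''\ge\frac3{16}$. So $\cN f_2\le-\frac16$, and hence $f_2\le-z/96$. Also $-z\,\cN h_2+4(1-z)h_2'\le z/100$. Thus $\cN^2h_3<0$ on $(0,1]$, and $\varpi_3(0)<0$ by \eqref{v3}. We fix a small $\eta\ne0$. Then
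$$
\pi_3(\mathsf b)-\pi_3(\mathsf a)=2\eta\varpi_3(0)+\mathcal O(\eta^2)\ne0 .
$$

\emph{Step 2.} Attach to both tips of $K$ infinite channels of width $2d$. In the channels, by Saint-Venant's estimate for the Dirichlet and Stokes problems, $W,\varphi_j,\pi_j$ differ from functions of $y_2$ by $\mathcal O(e^{-c|y_1|/d})$ for $|y_1|\ge2$, and $w_j$ is of this order. So we may cut off $W$, $\varphi_j$ and the stream functions near $|y_1|=3$ and use the results of Section~\ref{thin}.

We apply \eqref{scal} and Proposition~\ref{mouth} to the equations \eqref{rec} in turn. Here $g=0$ and $q=0$, and the forces are $o(d)$ in $L^1(N)$. Thus $\mathcal E\to0$, and each of the solutions converges to the solution in $K$. In particular, $4\rho_3\to\pi_3(\mathsf b)-\pi_3(\mathsf a)$ as $d\to0$. We fix a small $d$ and dilate the domain by $1/d$. This is the cell.

\emph{Step 3.} In the cell, $v=v^0+\mathcal O(\lambda)$ and $u=\lambda u^1+\mathcal O(\lambda^2)$, where $-\Delta u^1=-v^0\cdot\nabla W$. Also $\varphi=W+\mathcal O(\lambda)$ and $w=\mathcal O(\lambda^2)$. Hence
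$$
\mathcal T_{\rm cell}=2\lambda_1\lambda_2\int Wv^0\cdot\nabla u^1+\mathcal O(s^3)=2\lambda_1\lambda_2\|\nabla u^1\|^2+\mathcal O(s^3).
$$
On the axis, $v^0\cdot\nabla W=v_1^0\,\partial_1W$. Both factors are analytic, $v^0_1$ has non-zero limits, and $W$ is larger in the bump than at infinity. So $u^1\not\equiv0$.
\end{proof}

\subsection{Limit problem}

\begin{proposition}\label{exist}
There is a resonant deformation.
\end{proposition}

\begin{proof}
\emph{Step 1. Choice of the polynomial.} For small $s>0$ put $z_1=\rho(is)$ and $z_2=\rho(2is)$. Since $\im\rho(is)\sim-\rho_3s^3$, the numbers $z_1,\bar z_1,z_2,\bar z_2$ are distinct. Also $\rho'\neq0$ at $is$ and at $2is$. Let
$$
R(z)=(z-z_1)^2(z-\bar z_1)^2(z-z_2)(z-\bar z_2).
$$
For a real polynomial $\mathcal Q(z)=\sum_{j=0}^n\alpha_jz^j$ put
$$
\mathcal Q_j(z)=\sum_{i<j}\alpha_iz^i,\qquad \Sigma(\xi_1,\xi_2,\xi_3)=\sum_{j=1}^n\mathcal Q_j(\xi_1)\mathcal Q_j(\xi_2)\Big(\frac{\xi_3}{\xi_1\xi_2}\Big)^{j-1}.
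$$
We need the two sums $\Sigma(z_1,z_1,z_2)$ and $\Sigma(z_2,\bar z_1,z_1)$. For $\mathcal Q=R$ and any $n\ge6$ only the terms $j\le6$ contribute. As $s\to0$ we have $R\to(z-1)^6$, so both sums tend to $\sum_j\binom5{j}^2=252$. We fix $s$ so small that they are non-zero and that Proposition~\ref{cell} and \eqref{rem} apply.

Since $R>0$ on $[0,\infty)$, all coefficients of $(1+z)^{n-6}R$ are positive for large $n$, by P\'olya's theorem \cite[Theorem~56]{HLP}. Fix a large prime $n$ such that $z_1^n$ and $z_2^n$ are not real. Among the real multiples of $R$ of degree at most $n$, those with all $\alpha_j>0$ form a non-empty open set. The two sums are polynomials on this linear space and do not vanish identically. So we can choose a multiple $\mathcal Q$, with coefficients $\alpha^0_j>0$, such that both sums are non-zero and $z_1,z_2$ are roots of orders exactly $2$ and $1$.

\emph{Step 2. The dispersion relation.} For $\alpha$ near $\alpha^0$, let $\omega(\ell,\alpha)$ consist of $n+1$ segments of lengths $\ell\alpha_0,\dots,\ell\alpha_n$. They are separated by $n$ equally oriented bumps and closed by two mirror-image caps. We obtain $\omega(\ell,\alpha)$ from $\omega(\ell,\alpha^0)$ by stretching the middle thirds of the segments. This changes the coefficients by $\mathcal O(|\alpha-\alpha^0|)$, uniformly in $\ell$, and preserves the solutions that depend only on $y_2$. So the second estimate in \eqref{rem} holds also for complex $\alpha$ near $\alpha^0$.

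Take solutions of \eqref{a0} with $\max|c_j|=1$ and let $\ell\to\infty$. By \eqref{rem} their limits near the bumps solve the cell problem, so $c_j-\rho c_{j-1}\to0$. Hence, for large $\ell$, a solution with $c_0=0$ vanishes. By the Fredholm alternative there is a unique solution with $c_0=1$. For this solution $c_j\to\rho^j$, and
\begin{equation}\label{disp}
\ell^{-1}\int\varphi\,dy\to m(\lambda)\,\mathcal Q(\rho(\lambda)),\qquad \frac{\pi(\mathsf b)}{\pi(\mathsf a)}\to\rho(\lambda)^n .
\end{equation}
The convergence is locally uniform in complex $(\lambda,\alpha)$, so the derivatives converge too. The map $\alpha\mapsto(\mathcal Q(z_1),\mathcal Q'(z_1),\mathcal Q(z_2))$ is onto $\C^3$. We restrict $\alpha$ to a six-dimensional affine subspace through $\alpha^0$ on which this map is bijective. By the implicit function theorem there are $\alpha^\ell\to\alpha^0$ for which $\int\varphi$ has zeros of orders exactly $2$ and $1$ at $\lambda=is$ and $2is$.

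\emph{Step 3. The interaction coefficients.} Let $\lambda$ be one of $\pm is$, $2is$, and let $(u,v,P)$ solve \eqref{d0} in $\omega(\ell,\alpha^\ell)$. Apply Green's formula to the left of the $j$th midpoint. By \eqref{rem},
$$
m\,c_j\,g_j(\text{midpoint})=-P\int_{\rm left}\varphi\,dy+\mathcal O(e^{-c\ell})\Big(|P|+\max_i\sup|g_i|\Big).
$$
If $P=0$, it follows that all $g_j=0$ and the solution vanishes. So we may take $P=1/\ell$. Then the $g_j$ are bounded. To the left of the $j$th bump $g\to-\rho^{1-j}\mathcal Q_j(\rho)$, and at both caps $g\to0$. Thus the solution converges near each bump to the corresponding multiple of the cell solution, and near the caps to zero.

The terms of \eqref{T} that contain only the explicit parts \eqref{expl} contribute $\mathcal O(1/\ell)$ along the segments. In all other terms we can pass to the limit by \eqref{rem}. Therefore
$$
\mathcal T\to\mathcal T_{\rm cell}\;\Sigma\big(\rho(\lambda_1),\rho(\lambda_2),\rho(\lambda_3)\big)\ne0
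$$
for both pairs. We fix a large $\ell$.

\emph{Step 4. Finite $G$.} For $\tau\ne0$ the last equation in \eqref{adj} is equivalent to the pair
$$
\dv w=-\tau\Big(\varphi-|\omega|^{-1}\!\int\varphi\Big),\qquad\int\varphi=0 .
$$
Replace the second condition by $c_0=1$. The resulting problem is holomorphic in $\tau$ near $0$ and is uniquely solvable at $\tau=0$. Hence $\int\varphi$, as a function of $(\lambda,\tau,\alpha)$, is a local determinant and is holomorphic near $\tau=0$.

Put $k_1=s/G$, so that $\tau=-\lambda^2/G^2$. For large $G$ the implicit function theorem gives $\alpha$ near $\alpha^\ell$ for which {\bf R1} holds. As $G\to\infty$, the eigenfunctions of this problem and of its transpose converge to those of Steps 2 and 3, and $\tau p\to P\ne0$ uniformly. So {\bf R2} follows from Step 3, and {\bf R3} from \eqref{disp} and the choice of $n$.
\end{proof}

\subsection{Removal of the other stationary waves}

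\begin{proposition}\label{clean}
There is a deformation, resonant at some $(k_1,G_0)$, such that $k_1$ and $2k_1$ are the only critical wave numbers of $\omega_0$ at $G_0$.
\end{proposition}

\begin{proof}
For a resonant deformation let $\mathfrak m$ be the total multiplicity of the critical pairs $(k,G_0)$ with $k\ne k_1,2k_1$. It is finite by Subsection~\ref{res}. Choose a deformation with the least $\mathfrak m$, and suppose that there is such a pair $(k_*,G_0)$.

Fix a small ball in $\C^2$ around this pair. For a holomorphic function $\tilde\cD$ close to $\cD$, let $\Lambda[\tilde\cD]$ be the real part of the mean of the $G$-coordinates of the zeros of $(\tilde\cD,\tilde\cD^\#)$ in the ball, counted with multiplicity. The logarithmic residue formula \cite[Ch.~I]{AY} writes this mean as an integral over the sphere. So $\Lambda$ is continuously differentiable with respect to the supremum norm on a slightly larger ball.

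Consider $\omega_t$ or $\omega_t^{d,\ell}$ with $t$, $d$ and $G-G_0$ small, and suppose that $J=0$ for this domain at $G$. By Proposition~\ref{arm}(i),(ii), the deformation centred at this $t$ is again resonant. Its other critical wave numbers lie close to those counted in $\mathfrak m$. The total multiplicity of the complex zeros near each old pair is conserved. Since $\mathfrak m$ is minimal, all these zeros must be critical pairs with second coordinate $G$. Hence
\begin{equation}\label{LG}
\Lambda=G\quad\text{whenever}\quad J=0 .
\end{equation}

Without a channel, $J=0$ defines a curve $t(G)$, and \eqref{LG} shows that $\partial_t\Lambda\ne0$. So $\mathfrak c=\partial_t\Lambda\,(\partial_tJ)^{-1}$ is a non-zero real-linear functional on $\C^3$.

Now fix $G=G_0$ and attach channels of lengths $\ell$ and $\ell'$ at the same tip. Let $t^\ell,t^{\ell'}$ be the corresponding solutions of $J=0$. Put $Y=Y_\ell-Y_{\ell'}$ and
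$$
J_Y=\big((EY)(k_1),\ (EY)'(k_1),\ (EY)(2k_1)\big).
$$
By Proposition~\ref{arm}(i),(iii), we have $t^\ell-t^{\ell'}=-d^3(\partial_tJ)^{-1}J_Y+o(d^3)$. By \eqref{LG}, $\Lambda$ has the same value for both domains. Dividing the difference by $d^3$ and letting $d\to0$, we find
\begin{equation}\label{runge}
\mathfrak c(J_Y)=\Lambda'[\cD](EY).
\end{equation}
The right-hand side is a continuous functional of the restriction of $Y$ to a small disk around $k_*$.

Let $\ell'\to0$ and expand \eqref{runge} in powers of $\ell$. All odd Taylor coefficients of $\tanh$ are non-zero. So \eqref{runge} holds for $Y=k^{2j}$, $j\ge1$, and for all real combinations of these. By Runge's theorem such combinations can tend to zero near $k_*$ while $Y(k_1)$, $Y'(k_1)$ and $Y(2k_1)$ tend to arbitrary real numbers. Thus $\mathfrak c(J_Y)=0$ for arbitrary real values of these three numbers.

The same holds at the other tip. By {\bf R3} and the formula for $E$, the vectors $J_Y$ from the two tips span $\C^3$ over $\R$. So $\mathfrak c=0$, which is a contradiction.
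\end{proof}

\section{Justification}\label{just}

\begin{theorem}\label{main}
Let $\omega_*$ be an admissible domain, for instance a disk, and let $B$ be any disk centred at one of its tips. Then there are a simply connected domain $\omega\supset\omega_*$ with $C^\infty$ boundary, equal to $\omega_*$ outside $B$, and a flux $F>0$ such that problem \eqref{NS} has a localized solution.

The pressure of this solution satisfies $\mathsf p+Gx\to\mathsf p_\pm$ as $x\to\pm\infty$, where
\begin{equation}\label{jump}
F(\mathsf p_--\mathsf p_+)=\int_\Omega|\nabla(\bu-\bU)|^2>0 .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1. The cross-section.} Let the tip be the right one. Take the deformation of Proposition~\ref{clean}, with its left tip kept fixed. Shrink it and place it inside $B$, to the right of $\omega_*$. Its properties persist along the curve $J=0$ when $G$ is varied slightly. By Subsection~\ref{res} we can therefore assume that $\omega_*$ has no critical wave number at $G$.

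Join the two domains by a thin channel. By Remark~\ref{join} we obtain a deformation $\omega_t$ of the required shape. It satisfies {\bf R1} and {\bf R2} at $(k_1,G)$, and $\omega_0$ has no other critical wave numbers at $G$.

By \eqref{pole} and the Weierstrass preparation theorem, near $k_1$ and near $2k_1$ respectively,
$$
\cR(k)=\frac{\Phi_1(k,t)\otimes\Psi_1(k,t)}{(k-k_1)^2+a(k-k_1)+b}+\text{holomorphic},\qquad
\cR(k)=\frac{\Phi_2(k,t)\otimes\Psi_2(k,t)}{k-2k_1-e}+\text{holomorphic}.
$$
By {\bf R1}, $(a,b,e)\in\C^3$ are local coordinates in place of $t$. From now on $\Phi_j,\Psi_j$ without arguments denote the values at $k=jk_1$, $t=0$. By {\bf R2} the numbers
$$
\nu_2=\big(\mathcal B(\Phi_1,\Phi_1),\Psi_2\big),\qquad \nu_1=\big(\mathcal B(\Phi_2,\bar\Phi_1),\Psi_1\big)
$$
are non-zero, where $\mathcal B$ acts on the amplitudes of the corresponding waves.

Let $\gamma\in\C$ be close to $2$ and such that $\hat e=-\nu_1\nu_2/(2\gamma)$ is not real. For small $\delta>0$ and $\theta=(\theta_1,\theta_2)\in\R^2$ we choose $t$ so that
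$$
a=i\delta^2\theta_1,\qquad b=\delta^4(1+i\theta_2),\qquad e=\delta\hat e .
$$
Then $|t|=\mathcal O(\delta)$, and $\cR$ has no real poles. At $k=k_1+\delta^2\xi$ the first denominator equals $\delta^4\mathcal P_\theta(\xi)$, where $\mathcal P_\theta(\xi)=\xi^2+i\theta_1\xi+1+i\theta_2$. With $D=-i\partial_x$, the field $\bu=\bU+\bv$ solves \eqref{NS} provided that $\bv\in H^2(\Omega)$ and
\begin{equation}\label{fix}
\bv=-\tfrac12\cR(D)\,\mathcal B(\bv,\bv).
\end{equation}

\emph{Step 2. Reduction to the amplitude.} We measure fields by $\|\hat\bv\|_{L^1(dk)}+\delta\|\hat\bv\|_{L^2(dk)}$, where $\hat\bv$ is the Fourier transform in $x$. The norm in the cross-section is $\|\cdot\|_{H^2}+k^2\|\cdot\|$ for velocities and $\|\cdot\|$ for forces. By Young's inequality $\mathcal B$ is bounded uniformly in $\delta$.

Let $\mathcal W^j$ be the space of functions $A:\R\to\C$ with $(1+|\xi|)^j\hat A\in L^1\cap L^2$. These spaces are algebras. The norm of $A(\delta^2x)e^{ikx}$ in the above sense is the $\mathcal W^0$-norm of $A$.

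Let $\chi$ be the indicator of a small fixed interval around $k_1$, and let $A$ vary in a bounded subset of $\mathcal W^1$. We seek
$$
\bv=\bv_1+\bz,\qquad \bv_1=2\delta^{5/2}\re\Big[\chi(D)\Phi_1(D,t)\big(A(\delta^2x)e^{ik_1x}\big)\Big].
$$
Let $\cR'$ be $\cR$ with its singular term at $k_1$ removed on this interval, and with the conjugate term removed near $-k_1$. Then \eqref{fix} follows from the two equations
\begin{gather}
\bz=-\tfrac12\cR'(D)\,\mathcal B(\bv,\bv),\label{z}\\
\hat A(\xi)=-\frac{\delta^{-9/2}\chi(k)}{2\,\mathcal P_\theta(\xi)}\Big(\widehat{\mathcal B(\bv,\bv)}(k),\Psi_1(k,t)\Big),\qquad k=k_1+\delta^2\xi .\label{A}
\end{gather}

Since $\hat e\notin\R$, we have $\|\cR'\|\le C/\delta$. Also $\bv_1=\mathcal O(\delta^{5/2})$. So \eqref{z} is a contraction on a ball of radius $C\delta^4$, and
$$
\bz=-\tfrac12\cR'(D)\mathcal B(\bv_1,\bv_1)+\mathcal O(\delta^{11/2}).
$$
The Fourier transform of $\mathcal B(\bv_1,\bv_1)$ is supported near $0$ and $\pm2k_1$. Near $0$ the symbol $\cR'$ is bounded, and
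$$
\cR'(2k_1+\delta^2\xi)=-e^{-1}\Phi_2\otimes\Psi_2+\mathcal O(1+|\xi|).
$$
Freezing the symbols at $k_1$, $2k_1$ and $t=0$, and dropping the cut-off, costs a relative error $\mathcal O(\delta)$, because $A\in\mathcal W^1$. Hence
$$
\bz=2\delta^4\re\Big[\frac{\nu_2}{2\hat e}A^2(\delta^2x)\,\Phi_2\,e^{2ik_1x}\Big]+\mathcal O(\delta^5).
$$

We insert this in \eqref{A}. The term $\mathcal B(\bv_1,\bv_1)$ does not contribute, because of its support, and $\mathcal B(\bz,\bz)=\mathcal O(\delta^8)$. The term $\mathcal B(\bv_1,\bz)$ has order $\delta^{13/2}$, and its leading part near $k_1$ is the interaction of $\Phi_2$ with $\bar\Phi_1$. Since $\mathcal P_\theta(D)^{-1}$ maps $\mathcal W^0$ to $\mathcal W^2$, we obtain
\begin{equation}\label{amp}
A=\mathcal P_\theta(D)^{-1}\big(\gamma|A|^2A\big)+\mathcal F_\delta(A,\theta),\qquad \|\mathcal F_\delta\|_{\mathcal W^1}\le C_\gamma\delta .
\end{equation}
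The first derivatives of $\mathcal F_\delta$ in $(A,\theta)$ satisfy the same bound. Indeed, all the terms are multilinear in $A$, $\bar A$ and $\bz$, the denominator near $2k_1$ does not depend on $\theta$, and $\partial_\theta t=\mathcal O(\delta^2)$.

\emph{Step 3. The amplitude equation.} Without $\mathcal F_\delta$, equation \eqref{amp} reads
$$
-A''+\theta_1A'+(1+i\theta_2)A=\gamma|A|^2A .
$$
For $\gamma=2$ and $\theta=0$ it has the solution $A_0=\sech$. The linearization acts on the real and imaginary parts as $-\partial^2+1-6A_0^2$ and $-\partial^2+1-2A_0^2$. These self-adjoint operators have the kernels $\R A_0'$ and $\R A_0$. The derivatives of the equation in $\theta_1$ and $\theta_2$ are $A_0'$ and $iA_0$, so they span a complement of the range.

Add the conditions $\re\int AA_0'=0$ and $\im\int AA_0=0$. Then the linearization of \eqref{amp} without $\mathcal F_\delta$, taken in $(A,\theta)\in\mathcal W^1\times\R^2$, is an isomorphism. We first fix $\gamma$ close to $2$ and then take $\delta$ small. The implicit function theorem gives a solution $(A,\theta)$ of \eqref{amp} near $(A_0,0)$. We have thus found $t$ and a solution $\bv\in H^2(\R\times\omega_t)$ of \eqref{fix}. It is non-zero, because $\bz$ is much smaller than $\bv_1$.

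\emph{Step 4. Decay.} For the chosen $t$, $\cR$ has no poles in some strip $|\im k|\le c$. So $\cR(D)$ maps $L^2$ to $H^2$ also with the weight $e^{c|x|}$. We have $\bv\to0$ uniformly as $|x|\to\infty$. Hence for large $T$ the map
$$
\bv'\mapsto-\cR(D)\big(1_{|x|>T}\,\bv\cdot\nabla\bv'+1_{|x|<T}\,\bv\cdot\nabla\bv\big)
$$
is a contraction in $H^2$ both with and without the weight. Its fixed point is $\bv$. By local regularity all derivatives of $\bv$ and $\nabla(\mathsf p+Gx)$ decay exponentially.

Finally, multiply \eqref{NS} by $\bu$ and integrate over $|x|<T$:
$$
\int_{|x|<T}|\nabla\bu|^2=2TGF+F(\mathsf p_--\mathsf p_+)+o(1)\qquad\text{as }T\to\infty .
$$
The Poiseuille flow contributes $2TGF$ to the left-hand side. The cross term vanishes, because $\bv$ has zero flux. This gives \eqref{jump}.
\end{proof}

Dilation and the reflection $x\mapsto-x$ give the following statement.

\begin{corollary}
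For every $F\ne0$ there is a smooth simply connected cross-section for which \eqref{NS} has a solution $\bu\ne\bU$ with $\bu-\bU\in H^1(\Omega)$. Its translates form a continuum of such solutions.
\end{corollary}

\section{Comments}\label{comm}

{\bf 1.} Let $(\bu,\mathsf p)$ be the solution from Theorem~\ref{main}, and let $x_0\in\R$. In the thin pipe $\R\times\varepsilon\omega$ the functions
$$
\bu_\varepsilon=\varepsilon^{-1}\bu\Big(\frac{x-x_0}\varepsilon,\frac y\varepsilon\Big),\qquad
\mathsf p_\varepsilon=\varepsilon^{-2}\mathsf p\Big(\frac{x-x_0}\varepsilon,\frac y\varepsilon\Big)
$$
form a steady flow, and
$$
\varepsilon^3\mathsf p_\varepsilon=-G(x-x_0)+\varepsilon\,\mathsf p_\pm+\mathcal O\big(e^{-c|x-x_0|/\varepsilon}\big)\qquad\text{for }\pm(x-x_0)>0 .
$$
So the first corrector of the one-dimensional model has a non-zero jump at $x_0$. In \cite{KM} such jumps occur only at the vertex and are determined by the node. Here the point $x_0$ is arbitrary and the pipe is uniform. At a finite Reynolds number, therefore, the geometry and the flux need not determine the point interactions of the model on the graph.

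\medskip
{\bf 2.} As $\delta\to0$ in the proof of Theorem~\ref{main}, the cross-sections converge in $C^\infty$, $G$ stays fixed, and $\|\bu-\bU\|_{H^2(\Omega)}=\mathcal O(\delta^{3/2})$. Hence the radius of local uniqueness of the Poiseuille flow has no positive lower bound on $C^\infty$-compact families of cross-sections and fluxes. In particular, results such as those of \cite{WX} have no counterpart for general cross-sections.

\medskip
{\bf 3.} The source of the phenomenon is the coefficient $\rho_3$. The term of $\rho$ of order one vanishes for every bump, and the term of order two is real for imaginary $\lambda$. The term of order three turns the phase of the transverse flux in the same direction at each bump. After many bumps the contributions of the straight segments to the axial flux can cancel, and this allows a stationary wave.

\medskip
{\bf 4.} The cross-sections obtained here are not convex, and the proof gives no numerical value of the Reynolds number. It decides nothing for the circular pipe itself, for convex cross-sections or for the plane channel. We have not studied the stability of the localized solutions in time.

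\end{document}
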